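# A short proof of the $L^2$ curvature bound for noncollapsed manifolds with bounded Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Jiang–Naber theorem that a noncollapsed manifold with bounded Ricci curvature satisfies an a priori $L^2$ curvature bound. A stopping-time construction gives a packing estimate, and hence a Hardy inequality. This combines with Bochner's formula and the four-dimensional Chern–Gauss–Bonnet formula to bound the curvature. The same argument proves that the singular set of a limit space is rectifiable and has locally finite $(n-4)$-dimensional measure.

## 1. Introduction

Manifolds are smooth, connected and complete. The harmonic radius $r_h(x)$ is the supremum of the $r$ for which $B_r(x)$ carries harmonic coordinates with $\sup|g_{ab}-\delta_{ab}|+r\sup|\partial g_{ab}|\le10^{-n}$. It is $1$-Lipschitz unless it is identically infinite.

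We prove the following theorems of Jiang and Naber [14].

**Theorem 1.** *If $(M^n,g)$ satisfies $|\mathrm{Ric}|\le n-1$ and $\mathrm{Vol}\,B_1(p)>v_0>0$, then*
$$\frac1{\mathrm{Vol}\,B_1(p)}\int_{B_1(p)}|\mathrm{Rm}|^2\le C(n,v_0).$$
*Moreover, $\mathrm{Vol}\{x\in B_1(p):r_h(x)<s\}\le C(n,v_0)s^4$ for all $s>0$.*

**Theorem 2.** *Let $(X,p)$ be a pointed Gromov–Hausdorff limit of such manifolds, with singular set $S$. Then $\mathcal H^{n-4}(S\cap B_1(p))\le C(n,v_0)$, and $S$ is $(n-4)$-rectifiable. At $\mathcal H^{n-4}$-almost every point of $S$ the tangent cone is unique and equals $\mathbb R^{n-4}\times C(S^3/\Gamma)$, with $\Gamma\subset O(4)$ acting freely on $S^3$.*

### Previous results

Cheeger and Naber [7] proved that $S$ has codimension at least four. They obtained $L^q$ curvature bounds for $q<2$, and the $L^2$ bound for $n=4$, and they conjectured the general case.

Jiang and Naber [14] proved the conjecture using neck regions. Cheeger, Jiang and Naber [6] gave a second proof of Theorem 2 and of the sharp volume estimates, again using neck regions. The recent work of Huang–Zhang [12] on integral Ricci bounds and of Jiang–Liu [13] on Kähler manifolds follows the same scheme. I know of no earlier proof of Theorem 1 that avoids it.

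### What is new

The statements are not new; the proof is. Its central estimate is
$$\int\rho^{-2}|\nabla^2u|^2=o(1),$$
where $u$ is a harmonic splitting map and $\rho$ is an effective distance to the singular set. In [14] the corresponding integral is only shown to be bounded. Smallness is obtained there for a weighted $L^1$ norm, by a superconvexity argument that uses two-sided Ahlfors regularity. We need only an upper packing bound, and this is automatic for our choice of $\rho$.

| Ingredient of [14] | Here |
|---|---|
| Reifenberg parametrization and lower Ahlfors bound | Not needed |
| Induction on scales for the upper Ahlfors bound | A stopping time |
| Superconvexity estimate | Hardy's inequality |
| $\mathcal H$-volume and sharp parabolic pinching estimates | Chern's formula on the fibres of $u$ |
| Neck decomposition with five types of balls | One Vitali covering and a compactness argument |

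We use no result of [14] or [6]. The geometric inputs are listed in Section 2, and all predate [14]. As in [14], they include the codimension four theorem, which we need only in its qualitative form.

Several ideas are borrowed. Using $u$ as a bi-Lipschitz chart along the singular set, and a Green potential as a radial function, comes from [14]. Induction on a monotone density is used in [14, 16]. Control of the degeneration of $u$ by a square sum of Hessians appears in [6]. The function $\rho$ is modelled on the stopping-time distances of David and Semmes [10]. Gauss–Bonnet formulas were applied on fibres of splitting maps in [5], to derive regularity from assumed curvature bounds. Deriving a Hardy inequality from a positive supersolution is classical.

## 2. Background

For $n\le3$ the Ricci tensor determines the curvature and the theorems are classical. We assume $n\ge4$. When $n=4$, maps to $\mathbb R^{n-4}$ are constant and the arguments apply unchanged.

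Each manifold comes with a number $\kappa>0$ such that $|\mathrm{Ric}|\le(n-1)\kappa$, and $\kappa$ is rescaled with the metric. The *volume ratio* $V_r(x)$ is $\mathrm{Vol}\,B_r(x)$ divided by the volume of an $r$-ball in the simply connected space of curvature $-\kappa$.

A *limit* is a noncollapsed pointed Gromov–Hausdorff limit of such manifolds $M_j$, with $\kappa_j$ convergent. It is a *Ricci-flat limit* if $\kappa_j\to0$.

A *model of order $m\ge2$* is a space $\mathbb R^{n-4}\times\mathbb R^4/\Gamma$, where $\Gamma\subset O(4)$ has order $m$ and acts freely on $S^3$. We write its points as $(z,w)$ and call $\{w=0\}$ its *axis*. All its volume ratios are at least $1/m$, with equality on the axis. For $1\ne\gamma\in\Gamma$ we have $|\gamma w-w|\ge2\sin(\pi/m)|w|\ge4|w|/m$. Hence
$$V_r(z,w)=1\quad\text{if } r\le2|w|/m.\tag{1}$$

We use the following published results.

**(F1) Volume** [4, 9]. The ratio $V_r(x)\le1$ is nonincreasing in $r$. It is continuous in $(x,r)$ and under convergence to a limit, where volume means $\mathcal H^n$. In a Ricci-flat limit, $\lim_{r\to\infty}V_r(x)$ is independent of $x$.

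**(F2) Cones** [2, 3]. Suppose all volume ratios of a Ricci-flat limit $X$ are at least $v$, and $V_r(x)=v$ for some $r$. Then this equality holds for all $r$, and $X$ is a metric cone with vertex $x$. The vertices of such a cone form the set $\mathbb R^k\times\{o\}$ in an isometric splitting $X=\mathbb R^k\times C(Y)$.

**(F3) Splitting** [2, 3, 7]. For a map $u$ to $\mathbb R^k$, put $A^{ab}=\langle\nabla u^a,\nabla u^b\rangle$. A Ricci-flat limit of $(M_j,p_j)$ splits off $\mathbb R^k$ if and only if, for every $R$ and large $j$, there are harmonic maps $u_j:B_R(p_j)\to\mathbb R^k$ with
$$|\nabla u_j|\le C,\qquad\int_{B_R(p_j)}\big(|A_j-I|+|\nabla^2u_j|^2\big)\to0.$$
When the limit splits, one can take $C=C(n)$.

**(F4) Regularity** [1, 4]. There are $\varepsilon_n,c_n>0$ such that $\kappa r^2\le1$ and $V_r(x)\ge1-\varepsilon_n$ imply
$$r_h(x)\ge c_nr,\qquad\int_{B_{c_nr}(x)}|\mathrm{Rm}|^2\le C(n)r^{n-4}.$$
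The singular set of a limit is closed. If $x_j\to x$, then $r_h(x_j)$ tends to zero when $x$ is singular and is bounded below otherwise. On the regular set the metrics converge in $C^{1,\alpha}$ in harmonic coordinates. By Schauder theory, locally bounded functions whose Laplacians are locally bounded in Lipschitz norm subconverge there in $C^2_{\rm loc}$.

**(F5) Codimension four** [7]. The singular set of a limit has Hausdorff dimension at most $n-4$.

Consequently, a Ricci-flat limit $\mathbb R^{n-4}\times C(Y)$ is either $\mathbb R^n$ or a model. Indeed, $Y$ has no singular point, so it is a closed $3$-manifold with $\mathrm{Ric}=2g$, hence a spherical space form.

**(F6) Linear estimates** [3, 15, 17]. Suppose $\kappa R^2\le1$, $V_R(p)\ge v>0$ and $M\ne B_{4R}(p)$. Then the Dirichlet Green function of $B_R(p)$ satisfies $0<G(x,y)\le C(n,v)d(x,y)^{2-n}$.

On balls with $\kappa r^2\le1$, the Poincaré inequality and the mean value inequality for harmonic functions hold with dimensional constants. There are also cutoffs $0\le\chi\le1$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $|\Delta\chi|\le C(n)r^{-2}$.

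**(F7) Chern's transgression** [8]. On a Riemannian $4$-manifold $F$, not necessarily complete, put
$$P=|\mathrm{Rm}^F|^2-4|\mathrm{Ric}^F|^2+(\mathrm{scal}^F)^2.$$
A smooth unit vector field $e$ determines a vector field $Z$ with $\operatorname{div}Z=P$ and $|Z|\le C(|\mathrm{Rm}^F||\nabla e|+|\nabla e|^3)$. No orientation is needed. Thus, for compactly supported Lipschitz $\varphi\ge0$,
$$\int_F\varphi^2P\le C\int_F\varphi|\nabla\varphi|\big(|\mathrm{Rm}^F||\nabla e|+|\nabla e|^3\big).$$
By approximation, this holds for $C^1$ unit fields defined near $\operatorname{supp}\varphi$.

We record one consequence.

**Lemma 3.** *Let $X$ be a Ricci-flat limit whose volume ratios are all at least $v\in(0,1)$. Suppose $\{V_1=v\}$ supports a nonzero measure $\nu$ with $\nu(B_r(x))\le Cr^{n-4}$ for all $x$ and $r\le1$. Then $X$ is a model of order $1/v$, and $\nu$ is supported on its axis.*

*Proof.* By (F2), $X=\mathbb R^k\times C(Y)$ and $\nu$ is supported in $\mathbb R^k\times\{o\}$. The growth bound forces $k\ge n-4$. Apply (F5). ∎

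## 3. Reduction to a covering statement

For $s>0$ define
$$d\mu_s=\big(|\mathrm{Rm}|^2+s^{-4}\mathbf 1_{\{r_h<s\}}\big)\,d\mathrm{Vol}.$$
We rescale $s$ as a length, so that $\mu_s$ scales as length to the power $n-4$.

**Proposition 4.** *Let $o$ be a point on the axis of a model $X$ of order $m$. Put $v=1/m$ and let $\varepsilon>0$. There is $\delta>0$ with the following property.*

*If $\kappa\le\delta$ and $(M,p)$ is $\delta$-close to $(X,o)$ in pointed Gromov–Hausdorff distance, then there are finitely many balls $Q_i=B_{r_i}(x_i)$, with $r_i\le1$, such that the following hold for $W=B_1(p)\setminus\bigcup Q_i$.*

**(a)** *We have $\mu_s(W)\le1/\delta$ for all $s>0$, and $\sum r_i^{n-4}\le1/\delta$.*

**(b)** *Call $Q_i$ bad if $V_{r_i}(y)<v+\delta$ for some $y\in Q_i\cap B_1(p)$. Then $\sum_{\rm bad}r_i^{n-4}\le\varepsilon$.*

**(c)** *There are a $1$-Lipschitz function $\rho:B_1(p)\to(0,2]$ and a $(1/\delta)$-Lipschitz map $u:B_1(p)\to\mathbb R^{n-4}$ such that $\rho\le r_h/\delta$ on $W$, $\rho\le11r_i$ on $Q_i\cap B_1(p)$, and*
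$$|u(x)-u(x')|\ge\tfrac12d(x,x')\quad\text{whenever }\rho(x),\rho(x')\le\tfrac1{20}d(x,x').$$

We prove this in Section 4. Part (c) is used only for Theorem 2.

**Proof of Theorem 1.** Let
$$K(v)=\sup\ r^{4-n}\mu_s\big(B_r(x)\cap\{V_r\ge v\}\big),$$
where the supremum is over all $M,\kappa,x,r,s$ with $\kappa r^2\le1$. Under the hypotheses of Theorem 1 we have $V_1\ge V_2\ge c(n)v_0$ on $B_1(p)$. So it suffices to prove that $K(v)<\infty$ for every $v>0$.

The function $K$ is nonincreasing. Since $s^{-4}\mathbf 1_{\{r_h<s\}}\le r_h^{-4}$, (F4) and a covering give $K(1-\varepsilon_n)<\infty$. Suppose, for a contradiction, that
$$v:=\inf\{v'>0:K(v')<\infty\}>0.$$
Then $v<1$, and $K(v-1/j)=\infty$ for large $j$.

Take an example for $K(v-1/j)$, scaled so that $r=j$. Let $\nu_j$ be the restriction of its measure $\mu_s$ to $E_j=B_j(x)\cap\{V_j\ge v-1/j\}$. The number
$$\Lambda_j=\sup_{y,\ r\le1}r^{4-n}\nu_j(B_r(y))$$
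is finite, because $\nu_j$ has bounded density. Since $E_j$ is covered by $C(n)j^n$ unit balls, we can choose the example so that $\Lambda_j\ge j$.

Choose a ball realizing at least half of this supremum, and dilate the metric so that it becomes a unit ball $B_1(q_j)$. We still have $\kappa_j\le j^{-2}$, and $V_j\ge v-1/j$ on $E_j$. In addition,
$$\nu_j(B_1(q_j))\ge\Lambda_j/2,\qquad\nu_j(B_r(y))\le\Lambda_jr^{n-4}\quad(r\le1).\tag{2}$$

Along a subsequence, $(M_j,q_j)$ converges to a Ricci-flat limit $X$, and $\nu_j/\Lambda_j$ converges to a nonzero measure $\nu$ with $\nu(B_r(y))\le r^{n-4}$ for $r\le1$. Since $E_j$ meets $B_1(q_j)$, (F1) shows that all volume ratios of $X$ are at least $v$.

Suppose $V_1(y)>v'>v$ and $y_j\to y$. Then $V_1\ge v'$ on a ball of fixed small radius about $y_j$. This ball has $\nu_j$-measure at most $K(v')=o(\Lambda_j)$. Thus $\nu$ is supported in $\{V_1=v\}$. By Lemma 3, $X$ is a model of order $1/v$ and $\nu$ is supported on its axis.

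Fix a point $o$ on the axis, points $p_j\to o$, and $\varepsilon>0$. Apply Proposition 4 to $(M_j,p_j)$ for large $j$. Use (2) on the bad balls and the definition of $K$ on the others. This gives
$$\nu_j(B_1(p_j))\le\delta^{-1}+\delta^{-1}K(v+\delta)+\varepsilon\Lambda_j.$$
Divide by $\Lambda_j$, let $j\to\infty$, and then let $\varepsilon\to0$. We get $\nu(B_1(o))=0$ for every $o$ on the axis. So $\nu=0$, a contradiction. ∎

## 4. Proof of Proposition 4

Suppose the proposition fails for $\delta_j\to0$ and manifolds $(M_j,p_j)\to(X,o)$. We show that (a)–(c) hold for large $j$.

We usually omit the index $j$ and write $B_r=B_r(p)$. All assertions are for large $j$. The constants $C,c>0$ are independent of $j$, and $o(1)$ tends to zero as $j\to\infty$, uniformly in the other variables.

### Step 1. The stopping time

Choose $R_j\to\infty$ slowly and put $\Omega=B_{R_j}$. By (F1) and (F3), we can arrange the following:

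- $\kappa R_j^n\to0$ and $M\ne B_{4R_j}$;
- $V_r(x)\ge v-o(1)$ for $x\in\Omega$ and $r\le R_j$;
- there is a harmonic map $u:\Omega\to\mathbb R^{n-4}$ whose Hessian $H=\nabla^2u$ and Gram matrix $A$ satisfy
$$|\nabla u|\le C,\qquad\int_\Omega\big(|A-I|+|H|^2\big)=o(1).\tag{3}$$

Let $G$ be the Dirichlet Green function of $\Omega$. Define the scale-invariant quantity
$$U(y,r)=\int_\Omega\frac{|H|^2(x)}{(r+d(x,y))^{n-2}}\,dx.$$
We claim that, for some constant $C_0$,
$$\frac1{\mathrm{Vol}\,B_r(y)}\int_{B_r(y)}|A-I|\le C_0U(y,r)+o(1)\qquad(y\in B_1,\ 0<r\le R_j/2).\tag{4}$$

For $r\ge1$ this follows from (3). For $r\le1$, let $f$ be an entry of $A-I$. Bochner's formula gives $|\Delta f|\le C(|H|^2+\kappa)$. Write
$$f=f_0-\int_\Omega G(\cdot,x)\Delta f(x)\,dx,$$
with $f_0$ harmonic. By (3) and (F6), $\|f_0\|_{L^1(B_3)}=o(1)$, and hence $\sup_{B_2}|f_0|=o(1)$. The average of $G(\cdot,x)$ over $B_r(y)$ is at most $C(r+d(x,y))^{2-n}$. The term involving $\kappa$ contributes at most $C\kappa R_j^2=o(1)$. This proves (4).

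Put $\eta_j=\max\{\delta_j,V_1(p)-v\}$, so that $\eta_j\to0$. Call a pair $(y,r)\in B_1\times(0,\infty)$ *admissible* if
$$V_r(y)\le v+\eta_j\qquad\text{and}\qquad U(y,r)\le\frac1{4C_0}.$$
Increasing $r$ preserves admissibility, and $(p,1)$ is admissible. Define
$$\rho(x)=\inf\{r+d(x,y):(y,r)\text{ admissible}\}.$$
This function is $1$-Lipschitz and satisfies $|\rho-d(p,\cdot)|\le1$. For each fixed $j$ it has a positive lower bound, because $V_r\to1$ uniformly on $B_1$ as $r\to0$.

### Step 2. Blow-ups

**Lemma 5.** *Along any subsequence, let $x_j\in\overline B_2$ and $\ell_j>0$ satisfy $\rho(x_j)\le C\ell_j$ and $\ell_j\le C$. Divide distances, $\rho$, and $u-u(x_j)$ by $\ell_j$. Then, along a further subsequence:*

1. *$(M_j,x_j)$ converges to a model of order $m$.*
2. *$u$ converges to $Tz+\mathrm{const}$, where $T$ is a matrix with $TT^t\ge\frac12I$. The convergence is $C^2_{\rm loc}$ off the axis, and $\int_{B_R(x_j)}|H|^2\to0$ for every $R$.*
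3. *$\rho$ converges to a function $\rho_\infty\ge|w|$ such that $\rho_\infty(z,w')<\rho_\infty(z,w)$ whenever $|w'|<|w|$.*

*Proof.* Pass to a Ricci-flat limit $X'$, with Lipschitz limits $u_\infty$ and $\rho_\infty$. The rescaled domains $\Omega$ exhaust $X'$, and all volume ratios of $X'$ are at least $v$.

Suppose rescaled admissible pairs $(y_j,t_j)$ converge to $(y,t)$, where $t\ge0$. Then $V_{t+1}(y)\le v$, so (F2) gives
$$X'\text{ is a cone with vertex }y,\text{ and }V_r(y)=v\text{ for all }r.\tag{5}$$
Such a sequence exists because $\rho(x_j)$ is bounded. Fix one.

*Part 1.* Let $\lambda$ be a weak limit of the measures $|H|^2d\mathrm{Vol}$. Admissibility gives $\int(1+d(y,\cdot))^{2-n}d\lambda<\infty$. By dominated convergence,
$$R^{2-n}\lambda(\overline B_R(y))\to0\quad\text{as }R\to\infty.$$
The cone $(X',y)$ is invariant under scaling. A diagonal argument therefore gives slowly growing numbers $L_j\to\infty$ with the following property. After distances and $u$ are divided further by $L_j$, the spaces $(M_j,y_j)$ still converge to $X'$, and $\int_{B_R(y_j)}|H|^2\to0$ for every $R$.

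In these metrics, $|\nabla A|\le C|H|$ and the Poincaré inequality show that $A$ subconverges in $L^1_{\rm loc}$ to a constant matrix $A_0$. By (4) and admissibility, $A_0\ge\frac12I$. Applying (F3) to $A_0^{-1/2}u$ shows that $X'$ splits off $\mathbb R^{n-4}$. By (F5) and (5), it is a model of order $m$.

*Part 2.* Return to the scale $\ell_j$. By (F4), $u\to u_\infty$ in $C^2_{\rm loc}$ off the axis. The lift of $u_\infty$ to $\mathbb R^n$ is Lipschitz and harmonic off $\{w=0\}$.

A function that is harmonic off $\{w=0\}$ and locally $O(|w|^{-1})$ extends harmonically. Indeed, cutting off a test function at $|w|=t$ produces an error $O(t^{-1}t^{-2}t^4)$, which tends to zero.

By Liouville's theorem the lift is affine. It is invariant under a group that fixes no nonzero vector of $\mathbb R^4$, so it equals $Tz+\mathrm{const}$. Since $A$ is bounded and the axis has zero volume, $A\to TT^t$ in $L^1_{\rm loc}$. Then (4) gives $TT^t\ge\frac12I$. For a cutoff $\chi$ as in (F6), Bochner's formula gives
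$$2\int\chi|H|^2\le\int|\Delta\chi|\,\big|\operatorname{tr}(A-TT^t)\big|+C\kappa\int\chi\longrightarrow0.$$

*Part 3.* Given $x\in X'$, choose almost minimizing admissible pairs for points converging to $x$, and pass to a limit $(y,t)$. Then $\rho_\infty\le t+d(\cdot,y)$ everywhere, with equality at $x$. By (5), $y$ is on the axis. Both assertions follow. ∎

### Step 3. Packing

Put
$$\tau=\frac1{1000m},\qquad\theta(x)=V_{\tau\rho(x)}(x),\qquad\Sigma=\{x\in\overline B_2:\theta(x)\le\tfrac34\}.$$

**Lemma 6.** *Let $x,x'\in\overline B_2$ and $d=d(x,x')$. Then $|u(x)-u(x')|\ge d/2$ in each of the following cases:*

1. *$\rho(x),\rho(x')\le d/20$;*
2. *$x,x'\in\Sigma$ and $\rho(x),\rho(x')\le100d$.*

*Proof.* If not, apply Lemma 5 to a sequence of counterexamples, at scale $d$. The limit points $(z,w)$ and $(z',w')$ are at distance $1$.

In both cases $|w|,|w'|\le1/20$. In the first case this follows from $\rho_\infty\ge|w|$. In the second it follows from (1), since $V_{100\tau}\le3/4$ at both points. Hence $|z-z'|\ge9/10$, and $|T(z-z')|\ge9/(10\sqrt2)>1/2$. This is a contradiction. ∎

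The first case of the lemma gives
$$\mathrm{Vol}\big(\{\rho\le s\}\cap B_r(x)\big)\le Cs^4r^{n-4}\qquad(x\in M,\ s>0,\ r\le4R_j).\tag{6}$$
For $s\ge r$ this is volume comparison. For $1\le s\le r$, use $\{\rho\le s\}\subset\overline B_{2s}$. For $s<\min(1,r)$, take a maximal $20s$-separated subset of $\{\rho\le s\}\cap B_r(x)\subset B_2$. Its image under $u$ is $10s$-separated and has diameter at most $Cr$. It therefore has at most $C(r/s)^{n-4}$ points, which proves (6).

By Vitali's lemma, we can cover $\Sigma$ by finitely many balls
$$Q_i=B_{r_i}(x_i),\qquad x_i\in\Sigma,\qquad r_i=\rho(x_i)/10\le3/10,$$
such that the balls $B_{r_i/5}(x_i)$ are disjoint. These are the balls of the proposition. On $Q_i$ we have $9r_i\le\rho\le11r_i$.

By the second case of Lemma 6, the Euclidean balls $B_{r_i/20}(u(x_i))$ are disjoint. Since $u$ is Lipschitz on $\overline B_2$, comparing volumes in $\mathbb R^{n-4}$ gives
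$$\sum_{i:\ r_i+d(x_i,x)\le t}r_i^{n-4}\le Ct^{n-4}\qquad(x\in M,\ t>0).\tag{7}$$
In particular, $\sum_ir_i^{n-4}\le C$.

Let $D=\Sigma\cup(\overline B_2\setminus B_{3/2})$. By Lemma 5(2), $r_i^{2-n}\int_{Q_i}|H|^2=o(1)$ uniformly in $i$. Sum over $i$, and use (3) and $\rho\ge1/2$ outside $B_{3/2}$. We obtain
$$\int_D\rho^{-4}\le C,\qquad\int_D\rho^{-2}|H|^2=o(1).\tag{8}$$

### Step 4. Hardy's inequality and a radial function

Summing (6) over dyadic values of $s$ gives $\int_{B_r(x)}\rho^{-3}\le Cr^{n-3}$. Define
$$\Phi(x)=\int_\Omega G(x,y)\rho(y)^{-3}\,dy.$$
Then $\Phi\in C^2(\Omega)$, and
$$-\Delta\Phi=\rho^{-3},\qquad0<\Phi\le C/\rho.\tag{9}$$
For the upper bound, the ball $B_{\rho(x)/2}(x)$ contributes at most $C/\rho(x)$, because $\rho\ge\rho(x)/2$ there. Each dyadic annulus about $x$ of radius $t\ge\rho(x)/2$ contributes at most $Ct^{2-n}t^{n-3}=C/t$.

For compactly supported Lipschitz $\psi$ on $\Omega$, (9) gives the Hardy inequality
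$$c\int\frac{\psi^2}{\rho^2}\le\int\psi^2\frac{-\Delta\Phi}{\Phi}=\int\Big(2\psi\langle\nabla\psi,\nabla\log\Phi\rangle-\psi^2|\nabla\log\Phi|^2\Big)\le\int|\nabla\psi|^2.\tag{10}$$

The same function supplies the vector field for Chern's formula. Put
$$N=\{x\in\overline B_2:\theta(x)\ge\tfrac23\},$$
and let $\nabla^F$ denote differentiation along the fibres $F$ of $u$.

**Lemma 7.** *On $N$ we have*
$$r_h\ge c\rho,\qquad A\ge\tfrac13I,\qquad\rho|H|=o(1),$$
$$\rho^2|\nabla\Phi|+\rho^3|\nabla^2\Phi|\le C,\qquad\rho^2|\nabla^F\Phi|\ge c.$$

*Proof.* Suppose one of the estimates fails along points $x_j\in N$. Apply Lemma 5 with $\ell_j=\rho(x_j)$, and multiply $\Phi$ by $\ell_j$. This preserves (9).

The limit $x$ of the $x_j$ satisfies $V_\tau(x)\ge2/3>v$, so it is off the axis. The first three estimates follow from (F4) and Lemma 5(2). By (9) and (F4), $\Phi$ subconverges in $C^2_{\rm loc}$ off the axis to a function $\Phi_\infty$. This gives the fourth estimate. The tangent spaces of the fibres converge to the $w$-directions, so it remains to prove that $\nabla_w\Phi_\infty(x)\ne0$.

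Lift to $\mathbb R^n$. Both $\Phi_\infty$ and the Newtonian potential of $\rho_\infty^{-3}\le|w|^{-3}$ are bounded by $C/|w|$. Their difference is harmonic off the axis, and so extends harmonically, as in Lemma 5. Its averages over large balls tend to zero, so it vanishes. Thus $\Phi_\infty$ is that Newtonian potential.

Choose a $w$-coordinate $\xi_1$ whose value at $x$ is $t>0$. Let $\xi\mapsto\xi^*$ be reflection in the hyperplane $\{\xi_1=t\}$. Then
$$\partial_1\Phi_\infty(x)=c(n)\int_{\{\xi_1>t\}}\frac{\xi_1-t}{|\xi-x|^n}\Big(\rho_\infty(\xi)^{-3}-\rho_\infty(\xi^*)^{-3}\Big)\,d\xi.$$
For $\xi_1>t$, the reflection preserves $z$ and strictly decreases $|w|$. By Lemma 5(3), the integral is strictly negative. ∎

### Step 5. The two integral estimates

We first construct a cutoff. If $d=d(x,x')$ is small compared with $\rho(x)$, then $B_{\tau\rho(x')}(x')\subset B_{\tau\rho(x)+2d}(x)$. Volume comparison gives $\theta(x')\le\theta(x)+Cd/\rho(x)$. So $\theta$ has local Lipschitz constant at most $C/\rho$.

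Multiply a piecewise linear function of $\theta$ by one of $d(p,\cdot)$. This gives a Lipschitz function $0\le\varphi\le1$ with
$$\operatorname{supp}\varphi\subset N,\qquad\varphi=1\text{ on }B_{3/2}\setminus\Sigma,\qquad|\nabla\varphi|\le C\rho^{-1}\mathbf 1_D.$$
Consider the finite quantities
$$a=\int\varphi^2|\mathrm{Rm}|^2,\qquad b=\int\varphi^2\big(|\nabla H|^2+\rho^{-2}|H|^2\big).$$

**Estimate of $b$.** Commute derivatives in $\Delta u=0$ and use the contracted Bianchi identity. This gives $\Delta H=\mathrm{Rm}*H+\nabla\mathrm{Ric}*\nabla u$, where $*$ denotes a linear combination of contractions. By the product rule,
$$\Delta H=\mathrm{Rm}*H+\operatorname{div}Y,\qquad Y=\mathrm{Ric}*\nabla u,\qquad|Y|\le C\kappa.$$
Pair with $\varphi^2H$, integrate by parts, and absorb the terms linear in $\nabla H$:
$$\int\varphi^2|\nabla H|^2\le C\int|\nabla\varphi|^2|H|^2+C\int\varphi^2|\mathrm{Rm}||H|^2+C\kappa^2.$$
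By (10) with $\psi=\varphi|H|$, the right-hand side also bounds $b$, after increasing $C$. Its first term is $o(1)$ by (8). In the second term, use $|H|\le o(1)\rho^{-1}$ on $N$ and the Cauchy–Schwarz inequality. We get
$$b\le o(1)\big(1+\sqrt{ab}\big).\tag{11}$$

**Estimate of $a$.** By Lemma 7, $u$ is a submersion near $N$. On $N$, its Jacobian $J=\sqrt{\det A}$ lies between two positive constants, and its four-dimensional fibres have second fundamental form at most $C|H|$.

The Ricci identity gives $|\mathrm{Rm}(\cdot,\cdot,\cdot,\nabla u^k)|\le C|\nabla H|$ for each component $u^k$. So every component of $\mathrm{Rm}$ with an index normal to $F$ is $O(|\nabla H|)$. The Gauss equation then gives
$$|\mathrm{Rm}|\le|\mathrm{Rm}^F|+C\big(|\nabla H|+|H|^2\big),\qquad|\mathrm{Ric}^F|\le C\big(\kappa+|\nabla H|+|H|^2\big).$$
We have $|\mathrm{Rm}^F|^2\le P+4|\mathrm{Ric}^F|^2$, and $|H|\le\rho^{-1}$ on $N$. Hence
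$$|\mathrm{Rm}|^2\le2P+C\big(1+|\nabla H|^2+\rho^{-2}|H|^2\big)\quad\text{on }N.\tag{12}$$

The field $e=\nabla^F\Phi/|\nabla^F\Phi|$ is a $C^1$ unit field tangent to the fibres near $N$. On $N$, Lemma 7 and the Gauss equation give
$$|\nabla^Fe|\le C\,\frac{|\nabla^2\Phi|+|H||\nabla\Phi|}{|\nabla^F\Phi|}\le\frac C\rho,\qquad|\mathrm{Rm}^F|\le|\mathrm{Rm}|+\frac C{\rho^2}.$$
Apply (F7) on each fibre and integrate over $\mathbb R^{n-4}$. The coarea formula and (8) yield
$$\int\varphi^2PJ\le C\int_D\varphi\big(|\mathrm{Rm}|\rho^{-2}+\rho^{-4}\big)\le C\big(\sqrt a+1\big).$$
Multiplying (12) by $\varphi^2J$ and integrating gives $a\le C(1+b+\sqrt a)$. Therefore
$$a\le C(1+b).\tag{13}$$

Together, (11) and (13) give $b\le o(1)(1+b)$. So $b=o(1)$ and $a\le C$. Now use (8) on $\Sigma$, and use (3) outside $B_{3/2}$, where $\rho\ge1/2$. We conclude that
$$\int_{B_1\setminus\Sigma}|\mathrm{Rm}|^2\le C,\qquad\int_\Omega\rho^{-2}|H|^2=o(1).\tag{14}$$

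### Step 6. Conclusion

We have $W\subset B_1\setminus\Sigma\subset N$, so $r_h\ge c\rho$ on $W$. By (6), $\mathrm{Vol}(W\cap\{r_h<s\})\le Cs^4$. Since $C\le1/\delta_j$ for large $j$, this estimate, (7) and (14) prove (a). Part (c) follows from (3), Lemmas 6 and 7, and the choice of $r_i$.

For (b), note that $r_i+d(x_i,x)\ge\rho(x)/10$ for all $i$ and $x$. Summing (7) over dyadic values of $t\ge\rho(x)/10$ gives
$$\sum_i\frac{r_i^{n-4}}{(r_i+d(x_i,x))^{n-2}}\le\frac C{\rho(x)^2}.$$
Multiply by $|H|^2$ and integrate. By (14),
$$\sum_ir_i^{n-4}\,U(x_i,r_i)=o(1).\tag{15}$$

Let $Q_i$ be bad, and choose $y\in Q_i\cap B_1$ with $V_{r_i}(y)<v+\delta_j\le v+\eta_j$. Since $\rho(y)\ge9r_i>r_i$, the pair $(y,r_i)$ is not admissible. It satisfies the volume condition, so it violates the condition on $U$. Thus
$$\frac1{4C_0}<U(y,r_i)\le2^{n-2}U(x_i,r_i).$$
By (15), $\sum_{\rm bad}r_i^{n-4}=o(1)$, which proves (b). This completes the proofs of Proposition 4 and Theorem 1. ∎

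## 5. Proof of Theorem 2

Let $M_k\to X$ be the approximating manifolds.

**The measure bound.** Let $s<r\le1$, and take a finite $2s$-separated subset of $S\cap B_r(x)$. For large $k$, the balls of radius $s/2$ about approximating points in $M_k$ are disjoint. By (F4), they lie in $\{r_h<s\}$. The finiteness of $K$ bounds their total volume by $Cs^4r^{n-4}$, so there are at most $C(r/s)^{n-4}$ of them. Letting $s\to0$ gives
$$\mathcal H^{n-4}(S\cap B_r(x))\le Cr^{n-4}\qquad(r\le1).\tag{16}$$
Here $C$ depends only on $n$, $v_0$ and an upper bound for $d(p,x)$.

**Tangent cones.** Tangent cones of $X$ are Ricci-flat limits. By the stratification theorem [4], they are metric cones, and outside a set of dimension at most $n-5$ (empty if $n=4$) some tangent cone splits off $\mathbb R^{n-4}$. By (F5), almost all of $S$ is covered by the Borel sets
$$S_m=\{x:\lim_{r\to0}V_r(x)=1/m\},\qquad m\ge2.$$

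We use the following observation.

> $(*)$ If $x\in S_m$, $\ell_j\to0$ and $\mathcal H^{n-4}(S_m\cap B_{\ell_j}(x))\ge c\ell_j^{n-4}$, then every tangent cone along $\ell_j$ is a model of order $m$, based on its axis.

Indeed, by (16) the rescaled measures $\mathcal H^{n-4}|_{S_m}$ subconverge to a nonzero measure with the growth bound of Lemma 3. The volume ratios of the tangent cone are at least $1/m$ everywhere. By (F1), they are at most $1/m$ on the support of this measure. So Lemma 3 applies.

**Rectifiability.** By exhaustion, it suffices to show that every compact $S'\subset S_m$ of positive measure has a subset of positive measure that admits a bi-Lipschitz embedding in $\mathbb R^{n-4}$.

The upper density theorem [11, 2.10.19] gives $x\in S'$ and $\ell_j\to0$ with
$$\mathcal H^{n-4}(S'\cap B_{\ell_j}(x))\ge c(n)\ell_j^{n-4}.$$
By $(*)$, a subsequence of the rescalings at $x$ converges to a model of order $m$. Given $\varepsilon>0$, take $\delta$ from Proposition 4. Fix a large $j$ in this subsequence and rescale so that $\ell_j=1$. The proposition then applies to $M_k$, based at points converging to $x$, for all large $k$.

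After translating the maps $u$, pass to limits $\rho$ and $u$ on $B_1(x)$ of the functions in (c). The limit map $u$ is bi-Lipschitz on $\{\rho=0\}$.

Let $E\subset S'\cap B_1(x)\cap\{\rho>0\}$ be compact. At points $y_k\in M_k$ approximating points of $E$, we have $\rho_k(y_k)\ge c_E>0$ and $r_h(y_k)\to0$, uniformly. By (c), for large $k$ each $y_k$ lies in some $Q_i$ with $r_i\ge c_E/11$. This ball is bad, because
$$V_{r_i}(y_k)\le V_{c_E/11}(y_k)\le1/m+o(1)\quad\text{as }k\to\infty.$$
So $E$ is covered by balls of radii $3r_i$, with $Q_i$ bad. By (b) and (16), $\mathcal H^{n-4}(E)\le C\varepsilon$, where $C$ is independent of $\varepsilon$, $j$ and $E$. Choose $\varepsilon$ so that $C\varepsilon<c(n)$. Then $S'\cap B_1(x)\cap\{\rho=0\}$ has positive measure, as required.

**Uniqueness.** We have covered almost all of $S_m$ by countably many compact sets that are bi-Lipschitz to subsets of $\mathbb R^{n-4}$. Lebesgue's density theorem, applied to their images, gives
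$$\liminf_{r\to0}r^{4-n}\mathcal H^{n-4}(S_m\cap B_r(x))>0$$
for almost every $x\in S_m$. By $(*)$, all tangent cones at such a point are models of order $m$. There are only finitely many of these up to isometry, and the set of tangent cones at a point is connected. Hence the tangent cone is unique. ∎
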